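# Linear decompositions into rainbow paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edges of every properly edge-coloured graph on $n$ vertices can be partitioned into $O(n)$ rainbow paths. This settles a problem of Bonamy, Botler, Dross, Naia and Skokan, who asked only for a cover. The same proof shows that every Eulerian digraph on $n$ vertices can be decomposed into $O(n)$ directed paths, which removes the logarithmic factor from a theorem of Knierim, Larcher and Martinsson.

## 1. Introduction

Graphs are finite and simple. Digraphs have no loops or parallel arcs, but may have opposite arcs. A *decomposition* is a partition of the edge set.

Lovász [10] proved that every $n$-vertex graph decomposes into at most $n$ paths. To build separating path systems, Falgas-Ravry, Kittipassorn, Korándi, Letzter and Narayanan [5, Section 2] take such paths $P_j$ and find a decomposition into $O(n)$ matchings $M_i$ that is *orthogonal* to them, meaning that $|M_i\cap P_j|\le 1$ for all $i,j$. They apply this after splitting the graph at random into two halves. One half is treated with the help of the other, and then the roles are exchanged.

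We consider the converse problem, in which the matchings are given and the paths must be found. A decomposition into matchings is a proper edge-colouring, and a path orthogonal to it is *rainbow*: its edges have distinct colours.

> **Problem** (Bonamy, Botler, Dross, Naia and Skokan [3]). Can the edges of every properly edge-coloured $n$-vertex graph be covered by $O(n)$ rainbow paths?

### Previous results

A greedy argument gives a cover by $O(n\log n)$ rainbow paths. The authors of [3] note that $O(n)$ rainbow *trails* suffice. Liu, Xu and Yang [9] recently obtained a cover by $(1/2+o(1))n$ rainbow paths for graphs of linear minimum degree, and solved the complete multipartite case asymptotically. Linear covers are also known for several random graph models. See [9] for references; there the general problem is recorded as open.

For digraphs, even the uncoloured problem was open. Call a digraph *Eulerian* if $d^+(v)=d^-(v)$ for all $v$. Bienia and Meyniel, Dean, and Bollobás and Scott [2] conjectured that such a digraph decomposes into $O(n)$ directed cycles (see [8]). Knierim, Larcher, Martinsson and Noever [8] obtained $O(n\log\Delta)$ cycles, where $\Delta$ is the maximum degree. Knierim, Larcher and Martinsson [7] obtained $n(\log d+1)$ directed paths, where $d$ is the average out-degree. The existence of even one directed path of length $\Omega(d)$ was proved only in 2026; see Mubayi and Verstraete [11] and Riordan and Scott [13].

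### New results

**Theorem 1.** *There is an absolute constant $C$ such that every properly edge-coloured graph on $n$ vertices decomposes into at most $Cn$ rainbow paths.*

The linear order is best possible, since a colour class can have $\lfloor n/2\rfloor$ edges.

An arc-colouring is *proper* if arcs with the same tail have distinct colours, and so do arcs with the same head. Put
$$\operatorname{ex}(D)=\sum_v\max\{0,d^+(v)-d^-(v)\}.$$
Every decomposition of $D$ into directed paths has at least $\operatorname{ex}(D)$ members.

**Theorem 2.** *Let $D$ be an $n$-vertex digraph with $t\ge0$ proper arc-colourings. Then $D$ decomposes into at most $\operatorname{ex}(D)+O_t(n)$ directed paths, each rainbow in all $t$ colourings. In particular, every Eulerian digraph decomposes into $O(n)$ directed paths.*

Both theorems follow from a statement about labelled trails. An *$r$-labelling* of $D$ assigns to each arc $e$ two $r$-element subsets $A(e)$ and $B(e)$ of a finite set $\Lambda$, such that

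- arcs with the same tail have pairwise disjoint sets $A(e)$;
- arcs with the same head have pairwise disjoint sets $B(e)$.

Think of $e$ as requiring the labels $A(e)$ and spending the labels $B(e)$. A directed trail $e_1\dots e_k$ is *admissible* if $B(e_i)\cap A(e_j)=\emptyset$ whenever $i<j$.

**Theorem 3.** *For every $r\ge1$, every $r$-labelled digraph $D$ on $n$ vertices decomposes into at most $\operatorname{ex}(D)+O_r(n)$ admissible trails.*

### Method

We traverse $D$ by a random trail and cut the trail into two halves. Each half is treated with the help of the other, which resembles the splitting in [5]. In [5] the spare half supplies connecting edges, which then get used more than once. A decomposition cannot afford this. Here the spare half supplies uncertainty: given the *set* of arcs traversed so far, each arc is unlikely to have been the last one.

To exploit this, we measure the cost of finishing the decomposition when a random set of labels is forbidden for the current path. The total influence of all labels on this cost is bounded. Hence spending a label is cheap if the distribution of that label is well spread.

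We use the Margulis–Russo formula and the counting of Euler trails familiar from the BEST theorem. Averaging over random forbidden sets is similar in spirit to the permutation counting in [11, 13]. The only other tools needed for Theorem 3 are the inequalities of Markov, Chebyshev, Chernoff and Doob.

## 2. Consequences of Theorem 3

*Proof of Theorem 2.* Let the colourings be $c_1,\dots,c_t$, with palettes disjoint from each other and from $V(D)$. For an arc $e=uv$ put
$$A(e)=\{v,c_1(e),\dots,c_t(e)\},\qquad B(e)=\{u,c_1(e),\dots,c_t(e)\}.$$
This is a $(t+1)$-labelling. An admissible trail repeats no vertex and no colour. ∎

*Proof of Theorem 1.* Every graph has an orientation with $|d^+(v)-d^-(v)|\le1$ for all $v$: join a new vertex to the vertices of odd degree and orient along Euler tours. Such an orientation has $\operatorname{ex}\le n/2$. Apply Theorem 2 with $t=1$. ∎

**Corollary 4.** *Every $n$-vertex graph or Eulerian digraph has $t$ path decompositions, each of size $O_t(n)$, such that any two paths from different decompositions share at most one edge.*

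*Proof.* In the undirected case, first orient the graph as above. A decomposition into directed paths is a proper arc-colouring. Apply Theorem 2 repeatedly, using the earlier decompositions as the colourings. ∎

Consequently, for any edge $e$ and any $t-1$ other edges, one of these paths contains $e$ and avoids the others. For graphs and $t=2$, this recovers the linear bound on separating path systems from [3], with every edge used only twice.

A *tight path* in a $k$-uniform hypergraph is given by a sequence of distinct vertices. Its edges are all the sets of $k$ consecutive vertices.

**Corollary 5.** *For $k\ge2$, every $k$-uniform hypergraph on $n$ vertices decomposes into $O_k(n^{k-1})$ tight paths.*

The complete hypergraph shows that this order is best possible.

*Proof.* We round a linear program, in the manner of Beck and Fiala [1]. Take as nodes the $N\le n^{k-1}$ ordered $(k-1)$-tuples of distinct vertices. An ordering $v_1\dots v_k$ of an edge gives an arc from $(v_1,\dots,v_{k-1})$ to $(v_2,\dots,v_k)$. Label it with $A=\{v_k\}$ and $B=\{v_1\}$.

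Consider nonnegative weights on these arcs that sum to $1$ over the orderings of each edge and conserve flow at each node. The uniform weights are feasible. If the hypergraph has $m$ edges, an extreme solution has at most $m+N$ nonzero weights. So all but at most $N$ edges have a single ordering of weight $1$.

Use the exceptional edges as one-edge paths. The remaining edges give a $1$-labelled digraph with $\operatorname{ex}\le N$, because the discarded weight is at most $N$. Its admissible trails are tight paths, so Theorem 3 applies. ∎

The rest of the paper proves Theorem 3. Fix an $r$-labelled digraph $D=(V,E)$ with $n\ge2$ vertices.

## 3. A potential

For $H\subseteq E$, let $f(H)$ be the least number of admissible trails partitioning $H$. Single arcs are admissible, and so are subtrails of admissible trails. Hence
$$|f(H)-f(H-e)|\le1\qquad(e\in H).\tag{1}$$

For $u\in V$ and $X\subseteq\Lambda$, define
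$$F(H,u,X)=\min_P f(H\setminus P).$$
Here $P$ ranges over the admissible trails in $H$ that start at $u$ and satisfy $A(e)\cap X=\emptyset$ for all $e\in P$. The empty trail is allowed. Then $F$ is nondecreasing in $X$, and
$$f(H)-1\le F(H,u,X)\le f(H).\tag{2}$$
If $e=wu\in H$ and $A(e)\cap X=\emptyset$, then prefixing $e$ to a trail shows that
$$F(H,w,X)\le F(H-e,u,X\cup B(e)).\tag{3}$$

For the rest of this section $X$ is random. Choose $p$ uniformly in $[1/3,2/3]$, and then put each label into $X$ independently with probability $p$. Define
$$\Phi(H,u)=\mathbb E\,F(H,u,X),$$
$$I_{H,u}(\ell)=\mathbb E\big[F(H,u,X\cup\{\ell\})-F(H,u,X\setminus\{\ell\})\big].$$
We regard $I_{H,u}$ as a nonnegative vector in $\mathbb R^\Lambda$. We write $\mathbf 1_Z$ for the indicator vector of $Z\subseteq \Lambda$.

**Lemma 6.** *We have $\|I_{H,u}\|_1\le3$. Moreover, for every fixed $Z\subseteq\Lambda$,*
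$$\mathbb E\big[F(H,u,X\cup Z)-F(H,u,X)\big]\le3^{|Z|}\langle I_{H,u},\mathbf 1_Z\rangle .$$

*Proof.* Write $g=F(H,u,\cdot)$ and $g_\ell(X)=g(X\cup\{\ell\})-g(X\setminus\{\ell\})\ge0$. Differentiating the product measure gives the Margulis–Russo formula
$$\frac{d}{dp}\,\mathbb E[g(X)\mid p]=\sum_\ell\mathbb E[g_\ell(X)\mid p].$$
By (2), the integral of the left side over $[1/3,2/3]$ is at most $1$. This proves the first claim.

For the second, add the elements of $Z$ one at a time. Adding $\ell$ after a set $Z'\subseteq Z$ increases $g$ by at most $g_\ell(X\cup Z')$. Given $p$, the set $X\cup Z'$ is distributed as $X$ conditioned on $Z'\subseteq X$. This event has probability at least $3^{-|Z|}$. Hence $\mathbb E\,g_\ell(X\cup Z')\le3^{|Z|}I_{H,u}(\ell)$, and we sum over $\ell\in Z$. ∎

Let $K_w(H)$ be the set of arcs of $H$ with tail $w$. Put
$$y_w(H)=\frac1{|K_w(H)|}\sum_{b\in K_w(H)}\mathbf 1_{A(b)},$$
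with $y_w(H)=0$ if $K_w(H)$ is empty. The sets $A(b)$ in this sum are disjoint. So if $|K_w(H)|=k\ge1$, then
$$\|y_w(H)\|_\infty=1/k,\qquad\|y_w(H)\|_2^2=r/k.\tag{4}$$

The next lemma bounds the cost of moving along a random arc. It is essential that all the influences in it are evaluated *after* the move.

**Lemma 7.** *Let $K=K_w(H)$ have size $k\ge1$, let $u_e$ denote the head of $e$, and put $q=3^{-r}$. Then*
$$\Phi(H,w)\le\frac1k\sum_{e\in K}\Big[\Phi(H-e,u_e)+2\cdot27^r\big\langle I_{H-e,u_e},\,\mathbf 1_{B(e)}+y_w(H-e)\big\rangle\Big]+2\exp(-qk/8).$$

*Proof.* Write $F_e=F(H-e,u_e,\cdot)$ and $I_e=I_{H-e,u_e}$. Call $b\in K$ *free* if $A(b)\cap X=\emptyset$, and let $N$ be the number of free arcs. Given $p$, the arcs of $K$ are free independently, each with probability at least $q$. By Chernoff's inequality, the event $\mathcal G=\{N\ge qk/2\}$ fails with probability at most $\exp(-qk/8)$.

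Put $a_b(X)=1/N$ if $\mathcal G$ holds and $b$ is free, and $a_b(X)=0$ otherwise. Then $\sum_b a_b=1_{\mathcal G}$ and $0\le a_b\le2/(qk)$. By (3),
$$1_{\mathcal G}\,F(H,w,X)\le\sum_{e\in K}a_e(X)F_e(X\cup B(e)).\tag{5}$$

Let $Z_{e,e}=B(e)$, and let $Z_{e,b}=B(e)\cup A(b)$ for $b\ne e$. We claim that for all $e,b\in K$,
$$\mathbb E\big[a_e(X)F_e(X\cup B(e))\big]\le\mathbb E\big[a_b(X)F_e(X\cup Z_{e,b})\big].\tag{6}$$
This is trivial for $b=e$. Otherwise, let $\theta$ be an involution of $\Lambda$ that exchanges $A(e)$ with $A(b)$ and fixes all other labels. Then $\theta X$ has the same law as $X$, and $a_e(\theta X)=a_b(X)$. If $b$ is free for $X$, then $\theta X$ misses $A(e)$, so $\theta X\subseteq X\cup A(b)$. Replacing $X$ by $\theta X$ on the left of (6) and using the monotonicity of $F_e$ proves the claim.

Now average (6) over $b\in K$. Write $F_e(X\cup Z_{e,b})$ as $F_e(X)$ plus a nonnegative increment, and bound the increment by Lemma 6. As $|Z_{e,b}|\le2r$, this gives
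$$\mathbb E\big[a_e(X)F_e(X\cup B(e))\big]\le\frac1k\Big(\mathbb E[1_{\mathcal G}F_e(X)]+\frac{2\cdot9^r}{qk}\sum_{b\in K}\langle I_e,\mathbf 1_{Z_{e,b}}\rangle\Big).$$
Coordinatewise, $\frac1k\sum_b\mathbf 1_{Z_{e,b}}\le\mathbf 1_{B(e)}+y_w(H-e)$. Together with (5), this yields
$$\mathbb E[1_{\mathcal G}F(H,w,X)]\le\frac1k\sum_{e\in K}\Big(\mathbb E[1_{\mathcal G}F_e(X)]+2\cdot27^r\langle I_e,\mathbf 1_{B(e)}+y_w(H-e)\rangle\Big).$$

When $\mathcal G$ fails, we use $F(H,w,X)\le F_e(X)+2$, which holds for every $e\in K$ by (1) and (2). Adding the two cases proves the lemma. ∎

From now on, $\Phi$ and $I$ are deterministic functions of $(H,u)$, and the random set $X$ plays no further part.

## 4. A random trail

Add a new vertex $z$. For each $v\in V$, add $1+\max\{0,d^+(v)-d^-(v)\}$ arcs from $z$ to $v$, and $1+\max\{0,d^-(v)-d^+(v)\}$ arcs from $v$ to $z$. In the resulting multidigraph $D^*$, each $v\in V$ has in-degree and out-degree
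$$d(v)=1+\max\{d^+(v),d^-(v)\}\le n,$$
and $z$ has in-degree and out-degree
$$M=n+\operatorname{ex}(D).$$
The arcs of $D$ are called *real*. The symbols $d^\pm$ and $N^-$ always refer to $D$.

Independently at each $v\in V$, choose a uniformly random bijection from its in-arcs in $D^*$ to its out-arcs in $D^*$. Following these bijections partitions the arcs of $D^*$ into

- $M$ *routes*, which go from $z$ to $z$ without visiting $z$ in between, and
- some closed trails avoiding $z$, whose union we call $L$.

List the routes in an independent, uniformly random order $R_1,\dots,R_M$. Let $W=e_1e_2\dots$ be their concatenation.

Revealing the random choices as they are needed gives a second description of $W$. It starts at $z$ and always leaves its current vertex along a uniformly random unused arc. It stops when it is at $z$ and no unused arc leaves $z$.

Let $U_t=\{e_1,\dots,e_t\}$ and $H_t=E\setminus U_t$. Let $u_t$ be the position of $W$ after $t$ steps. The set $U_t$ determines $u_t$, through its in-degrees and out-degrees. For $0\le s\le M$, let $\tau_s$ be the time at which the first $M-s$ routes have just been completed. This is a stopping time. All processes are held constant after the final time $\tau_0$.

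**Lemma 8 (the last arc is uncertain).** *Let $U$ be a possible value of $U_t$ for which $u_t=u\ne z$. Suppose that $U$ has $j+1\ge2$ arcs entering $u$. Then $\mathbb P(e_t=e\mid U_t=U)\le1/j$ for every arc $e$.*

*Proof.* Every trail from $z$ with arc set $U$ is an initial segment of $W$ with the same probability, namely
$$\prod_{v\in V\cup\{z\}}\ \prod_{i=0}^{d_U^+(v)-1}\frac1{d^+_{D^*}(v)-i}.$$
Such a trail consists of a segment ending at the first arrival at $u$, followed by $j$ excursions from $u$ to $u$. Cyclically permuting these excursions divides the trails into classes of size $j$. Within each class, the last arcs are distinct. ∎

**Lemma 9 (routes are spread out).** *We have $\mathbb E|L|\le2n$. Further, let $Q$ be a set of $a\ge1$ arcs of $D^*$ with a common tail $v\in V$. Let $J\subseteq\{1,\dots,M\}$ be fixed and nonempty, and put $\delta=|J|/M$. Then the number $N$ of arcs of $Q$ on the routes $R_j$, $j\in J$, satisfies*
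$$\mathbb EN\le\delta a,\qquad\mathbb EN^2\le\delta^2a^2+3\delta a,\qquad\mathbb P\Big(N<\frac{\delta a}4\Big)\le\frac{52}{\delta a}.$$

*Proof.* Fix an arc $e$ with tail $v$. Follow the bijections from $e$, revealing them as needed, until we reach $z$ or are about to repeat $e$. Let $\rho(e)$ be the number of arrivals at $v$.

At a vertex $x\notin\{v,z\}$, the next arc is uniform among the untraversed out-arcs of $x$. At least one of these leads to $z$, and at most one leads to $v$. So after each departure from $v$, the conditional probability of returning to $v$ before reaching $z$ is at most $1/2$. Thus $\mathbb P(\rho(e)\ge j)\le2^{-j}$, and $\mathbb E\rho(e)\le1$.

At the $j$th arrival at $v$, the next arc is $e$ with probability $1/(d(v)-j+1)\le j/d(v)$. Hence
$$\mathbb P(e\in L)\le\sum_{j\ge1}\frac{j2^{-j}}{d(v)}=\frac2{d(v)}.$$
It follows that $\mathbb E|L|\le2n$ and $\mathbb E|Q\cap L|\le2$.

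Let $S=\sum_{j=1}^M|Q\cap R_j|^2$. An arc $e\in Q$ on a route is followed on that route by at most $\rho(e)$ arcs of $Q$. So $S\le a+2\sum_{e\in Q}\rho(e)$, and therefore $\mathbb ES\le3a$.

Now condition on the bijections. The routes with indices in $J$ form a uniform sample without replacement. So $N$ has conditional mean $\delta|Q\setminus L|$. Its conditional variance is at most $\delta S$, since the inclusion indicators are negatively correlated. The bounds on $\mathbb EN$ and $\mathbb EN^2$ follow.

Finally, Markov's inequality gives $\mathbb P(|Q\cap L|>a/2)\le4/a$. Outside this event the conditional mean of $N$ is at least $\delta a/2$. By Chebyshev's inequality,
$$\mathbb P\Big(N<\frac{\delta a}4\Big)\le\frac4a+\frac{\delta\,\mathbb ES}{(\delta a/4)^2}\le\frac{52}{\delta a}.\qquad∎$$

For $u\in V$ define
$$\mu_u=\sum_{w\in N^-(u)}\frac1{d^+(w)},\qquad Y_u(t)=1+\Big\|\sum_{w\in N^-(u)}y_w(H_t)\Big\|_\infty .$$
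Each $w$ contributes at most $1$ to $\sum_u\mu_u$, so
$$\sum_{u\in V}\mu_u\le n.\tag{7}$$

When a fraction $\delta$ of the routes remains, the nonzero entries of a single vector $y_w$ have typically grown by a factor of about $1/\delta$. The next lemma bounds the growth of $Y_u$ by $1/\sqrt\delta$. This saving avoids a logarithmic loss at the end of the trail.

**Lemma 10.** *For $u\in V$ and $1\le s\le M$,*
$$\Big(\mathbb E\max_{t\le\tau_s}Y_u(t)^2\Big)^{1/2}\le9\sqrt r\,(1+\mu_u)\sqrt{M/s}.$$

*Proof.* Let $w\in N^-(u)$. Put $\hat y_w(t)=y_w(H_t)$ as long as $K_w(H_t)\ne\emptyset$, and afterwards let $\hat y_w$ keep its last value. Then $0\le y_w(H_t)\le\hat y_w(t)$ coordinatewise.

The vector $\hat y_w$ changes only when $W$ leaves $w$ along a real arc while at least two real arcs are available there. The arc taken is uniform among these. Deleting a uniformly random member from a list of at least two vectors preserves their average in expectation. Hence $\hat y_w$ is a martingale.

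Put $Z(t)=\sum_{w\in N^-(u)}(\hat y_w(t)-\hat y_w(0))$. At each step at most one summand changes. By the orthogonality of martingale increments and (4),
$$\mathbb E\|Z(\tau_s)\|_2^2=\sum_w\Big(\mathbb E\|\hat y_w(\tau_s)\|_2^2-\|\hat y_w(0)\|_2^2\Big)\le\sum_w\mathbb E\,\frac r{\max\{1,|K_w(H_{\tau_s})|\}}.$$

The set $H_{\tau_s}$ contains all real arcs of the last $s$ routes. Apply Lemma 9 to these routes, with $Q=K_w(E)$ and $\delta=s/M$. It gives
$$\mathbb E\,\frac1{\max\{1,|K_w(H_{\tau_s})|\}}\le\frac4{\delta d^+(w)}+\frac{52}{\delta d^+(w)}.$$
Thus $\mathbb E\|Z(\tau_s)\|_2^2\le56r\mu_u/\delta$. Doob's $L^2$ inequality, applied to the submartingale $\|Z(t)\|_2$, gives
$$\mathbb E\max_{t\le\tau_s}\|Z(t)\|_2^2\le224\,r\mu_u/\delta .$$

By (4), $\|\sum_w\hat y_w(0)\|_\infty\le\mu_u$. Hence $Y_u(t)\le1+\mu_u+\|Z(t)\|_2$. The lemma follows from the triangle inequality in $L^2$, since $\sqrt{224\mu_u}\le8(1+\mu_u)$. ∎

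## 5. Proof of Theorem 3

We first decompose the later part of $W$ with the help of the earlier part.

**Proposition 11.** *Let $1\le m\le2M/3$ be an integer, and let $E_m$ be the set of real arcs on the last $m$ routes. Then $\mathbb Ef(E_m)\le m+O_r(n)$.*

*Proof.* Call step $t$ *late* if $\tau_m<t\le\tau_0$. This event is determined by the first $t-1$ steps. It is also determined by the set $U_t$ alone, because it says that $|U_t|=t$ and that more than $M-m$ arcs of $U_t$ leave $z$.

**Step 1: telescoping.** Put $\Psi_t=\Phi(H_t,u_t)$ if $u_t\ne z$, and $\Psi_t=f(H_t)$ if $u_t=z$. We have $H_{\tau_m}=E_m\cup L$ and $H_{\tau_0}=L$. By (1), $f(E_m)\le f(E_m\cup L)+|L|$ and $f(L)\le|L|$. Therefore
$$f(E_m)\le2|L|+\sum_{t\text{ late}}(\Psi_{t-1}-\Psi_t).$$
By (2), each of the $m$ late steps leaving $z$ contributes at most $1$ to this sum. Each step entering $z$ contributes at most $0$.

For the real steps we use Lemma 7. Given the past, and given that $e_t$ is real, $e_t$ is uniform in $K_{u_{t-1}}(H_{t-1})$. If step $t$ is late and $e_t$ is a real arc with tail $w$, define
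$$x_t=\mathbf 1_{B(e_t)}+y_w(H_t).$$
Otherwise put $x_t=0$. Let $I_t=I_{H_t,u_t}$, with $I_t=0$ if $u_t=z$.

For each $w$ and $k$, there is at most one real step that leaves $w$ when exactly $k$ real arcs are available there. So the error terms from Lemma 7 total at most $2n\sum_{k\ge1}\exp(-qk/8)=O_r(n)$. Since $\mathbb E|L|\le2n$, we obtain
$$\mathbb Ef(E_m)\le m+O_r(n)+2\cdot27^r\sum_t\mathbb E\langle I_t,x_t\rangle.\tag{8}$$

**Step 2: forgetting the order of the arcs.** Put $\beta_t=\|\mathbb E[x_t\mid U_t]\|_\infty$. The vector $I_t$ is a function of $U_t$, so Lemma 6 gives
$$\mathbb E\langle I_t,x_t\rangle=\mathbb E\big\langle I_t,\mathbb E[x_t\mid U_t]\big\rangle\le3\,\mathbb E\beta_t.\tag{9}$$
We always have $\beta_t\le2$. Also $\beta_t=0$ unless step $t$ is late and $u_t\ne z$.

Suppose that $u_t=u\ne z$ and that $W$ has arrived at $u$ exactly $j\ge1$ times before step $t$. By Lemma 8, coordinatewise,
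$$\mathbb E[x_t\mid U_t]\le\frac1j\sum_{w\in N^-(u)}\big(\mathbf 1_{B(wu)}+y_w(H_t)\big).$$
The sets $B(wu)$ are pairwise disjoint, so
$$\beta_t\le Y_u(t)/j.\tag{10}$$

**Step 3: the cost at one vertex.** Fix $u\in V$ and write $d=d(u)$. We claim that
$$\mathbb E\sum_{t:\,u_t=u}\beta_t=O_r(1+\mu_u).\tag{11}$$
Each route enters $u$ as often as it leaves $u$. We may therefore count arrivals at $u$ using Lemma 9, with $Q$ the set of all $d$ out-arcs of $u$ in $D^*$.

Let $\mathcal B$ be the event that the first $M-m$ routes arrive at $u$ fewer than $d/12$ times. Since $M-m\ge M/3$, Lemma 9 gives $\mathbb P(\mathcal B)\le156/d$. The sum in (11) is always at most $2d$. So $\mathcal B$ contributes at most $312$ to its expectation.

Let $s_0=\lceil M/d\rceil$. Since $d\le M$, we have $s_0\le2M/d$. The last $s_0$ routes therefore arrive at $u$ at most twice in expectation, and they contribute at most $4$.

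To handle the other late routes, give $R_j$ the *rank* $M-j+1$. For each $s\in\{s_0,2s_0,4s_0,\dots\}$ with $s<m$, consider the block of routes whose ranks lie in $(s,\min\{2s,m\}]$. These blocks cover all the remaining late routes. Let $N_s$ be the number of arrivals at $u$ in block $s$, and put $\delta_s=s/M$. The block has at most $s$ routes, and $\delta_sd\ge1$. So Lemma 9 gives
$$\mathbb EN_s^2\le\delta_s^2d^2+3\delta_sd\le4\delta_s^2d^2.$$

Block $s$ is completed at time $\tau_s$. Outside $\mathcal B$, inequality (10) applies at every late arrival at $u$, with $j\ge d/12$. By the Cauchy–Schwarz inequality and Lemma 10, the contribution of block $s$ outside $\mathcal B$ is at most
$$\frac{12}d\,\mathbb E\Big[N_s\max_{t\le\tau_s}Y_u(t)\Big]\le\frac{12}d\cdot2\delta_sd\cdot\frac{9\sqrt r\,(1+\mu_u)}{\sqrt{\delta_s}}=216\sqrt r\,(1+\mu_u)\sqrt{\delta_s}.$$
The numbers $\delta_s$ are less than $1$ and double from one block to the next. Hence $\sum_s\sqrt{\delta_s}<4$, which proves (11).

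Summing (11) over $u$ and using (7) gives $\sum_t\mathbb E\beta_t=O_r(n)$. The proposition now follows from (8) and (9). ∎

It remains to exchange the roles of the two halves.

*Proof of Theorem 3.* Let $G_1$ be the set of real arcs on the first $\lfloor M/2\rfloor$ routes. Let $G_2$ be the set of real arcs on the last $\lceil M/2\rceil$ routes. Since $M\ge2$, both numbers of routes lie between $1$ and $2M/3$. Proposition 11 gives
$$\mathbb Ef(G_2)\le\lceil M/2\rceil+O_r(n).$$

Reverse every arc of $D$ and exchange $A$ with $B$. The result is again an $r$-labelled digraph, with the same value of $\operatorname{ex}$. Its admissible trails are exactly the reversals of the admissible trails of $D$. Inverting all the bijections and reversing the order of the routes gives exactly the random construction of Section 4 for this digraph. In it, the reversal of $G_1$ is the set of real arcs on the last $\lfloor M/2\rfloor$ routes. So Proposition 11 also gives
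$$\mathbb Ef(G_1)\le\lfloor M/2\rfloor+O_r(n).$$

The sets $G_1$, $G_2$ and $L$ partition $E$. Therefore
$$f(E)\le\mathbb E\big[f(G_1)+f(G_2)+|L|\big]\le M+O_r(n)=\operatorname{ex}(D)+O_r(n).\qquad∎$$

## 6. Concluding remarks

The implied constant in Theorem 3 is $2^{O(r)}$, and we have not optimised it. Our results do not improve the sharp constant for dense graphs in [9], or the bound $7.75n$ for separating path systems of undirected graphs in [4]. The best constant in Theorem 1 is at least $5/6$, by an example in [9].

Every graph is now known to decompose into $O(n)$ cycles and edges [6, 12]. That theorem has no rainbow analogue: the $n$-vertex hypercube, coloured by directions, has $\frac12n\log_2n$ edges and no rainbow cycle.

The conjecture that Eulerian digraphs decompose into $O(n)$ directed *cycles* is not settled here. Our argument depends on (2), which says that a path can be ended anywhere at a cost of one, and we know no counterpart of this for cycles.
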